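\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\HH{{\mathbb H}}
\def\CP{{\mathbb C\mathbb P}^1}
\def\dens{\operatorname{dens}}
\def\ord{\operatorname{ord}}
\def\PSL{\operatorname{PSL}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\begin{document}

\title{On meromorphic functions which share four values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1926 Nevanlinna found all pairs of meromorphic functions which share four values counting multiplicities. We find all pairs which share four values ignoring multiplicities, with no assumption on their growth. Besides the pair of Nevanlinna there are, up to obvious transformations, only the examples of Gundersen, Reinders, and Steinmetz, which correspond to the modular curves $X_0(12)$, $X_0(24)$, and $X_0(36)$. In particular, a meromorphic function is determined by the preimages of four values unless these values form one of three exceptional configurations.
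\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the system of equalities
\begin{equation}\label{1}
f^{-1}\{a\}=g^{-1}\{a\},\qquad a\in A,
\end{equation}
where $A=\{a_1,a_2,a_3,a_4\}$ consists of four points of $\CP$ and $f,g$ are distinct non-constant meromorphic functions on $\C$. If \eqref{1} holds, then $f$ and $g$ are said to share the values $a_j$. A point at which $f$ and $g$ have multiplicities $p$ and $q$ will be called a point of type $(p,q)$.

Any solution of \eqref{1} produces further ones. We may interchange $f$ and $g$, precompose them with a non-constant entire function, or apply one M\"obius transformation to $f$, $g$, and $A$. Furthermore, if two functions $U,V$ share four values on $\C^*$ or on an elliptic curve, then so do $U\circ h$ and $V\circ h$ for any non-constant holomorphic map $h$ from $\C$ to this curve. Four such pairs are known.

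The simplest one is
\begin{equation}\label{e1}
U=t,\qquad V=1/t,\qquad t\in\C^*,\qquad A=\{0,\infty,1,-1\}.
\end{equation}
The first example with unequal multiplicities is due to Gundersen \cite{g1}:
\begin{equation}\label{e2}
U=\frac{t+1}{(t-1)^2},\qquad V=\frac{(t+1)^2}{8(t-1)},\qquad t\in\C^*,\qquad A=\{0,\infty,1,-1/8\}.
\end{equation}
Here the four values are taken at $t=-1,1,3,-3$, with types $(1,2)$, $(2,1)$, $(1,2)$, $(2,1)$.

The other two examples are defined on elliptic curves. The example of Reinders \cite{r1} is
\begin{equation}\label{e3}
U=\frac{uv}{4(u+1)},\qquad V=\frac{(u+4)v}{4(u+1)^2},\qquad v^2=u(u+1)(u+4),
\end{equation}
with $A=\{0,\infty,1,-1\}$. We have
$$U^2-1=\frac{(u-2)(u+2)^3}{16(u+1)},\qquad V^2-1=\frac{(u-2)^3(u+2)}{16(u+1)^3},$$
and $U=V$ for $u=\pm2$. Each value is taken at two points, of types $(1,3)$ and $(3,1)$. The example of Steinmetz \cite{s1} may be written as
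\begin{equation}\label{e4}
U=\frac{4-s^3}{3s^2},\qquad V=\frac{4-t^3}{3t^2},\qquad st(s+t)=2,
\end{equation}
with $A=\{\infty,1,e^{2\pi i/3},e^{4\pi i/3}\}$. Here $U-1=-(s-1)(s+2)^2/(3s^2)$, and each value is taken at three points, of types $(1,1)$, $(1,4)$, and $(4,1)$.

Our main result is that this list is complete.

\vskip0.2cm
\noindent{\bf Theorem A.} {\it Suppose that distinct non-constant meromorphic functions $f,g$ on $\C$ share four values. Then, after a M\"obius transformation of $f$, $g$, and these values, and a possible interchange of $f$ and $g$,
$$f=U\circ h,\qquad g=V\circ h,$$
where one of the following conditions holds:

$1)$ $U,V,A$ are given by \eqref{e1}, and $h$ is an entire function without zeros;

$2)$ $U,V,A$ are given by \eqref{e2}, and $h$ is an entire function without zeros;

$3)$ $U,V,A$ are given by \eqref{e3}, and $h$ is a holomorphic map from $\C$ to the projective curve $v^2=u(u+1)(u+4)$;

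$4)$ $U,V,A$ are given by \eqref{e4}, and $h$ is a holomorphic map from $\C$ to the projective curve $st(s+t)=2$.}
\vskip0.2cm

The problem goes back to Nevanlinna \cite{n}. He proved that distinct functions cannot share five values, and that 1) holds if four values are shared counting multiplicities. Gundersen \cite{g1}, \cite{g2} showed that it is enough to count multiplicities for two of the values, and Mues \cite{mu} obtained further results in this direction. Reinders \cite{r1}, \cite{r2} characterized \eqref{e3} and \eqref{e2} under assumptions on the multiplicities. To our knowledge, it has remained open whether other examples exist, and even whether \eqref{1} forces $f$ and $g$ to be algebraically dependent (see the survey \cite{s2}).

Theorem A shows that the fifth value in Nevanlinna's theorem is almost always superfluous.

\vskip0.2cm
\noindent{\bf Theorem B.} {\it The four values of a set $A$ can be shared by two distinct non-constant meromorphic functions if and only if a M\"obius transformation takes $A$ to one of the sets}
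$$\{0,\infty,1,-1\},\qquad \{0,\infty,1,-1/8\},\qquad \{\infty,1,e^{2\pi i/3},e^{4\pi i/3}\}.$$

The best known special case of the problem is Gundersen's question whether it is enough to count multiplicities for one value. The solution of this question is the subject of the recent preprint \cite{lwy} of Li, Wang, and Yi. We claim no priority for the next statement, which we obtain independently as a corollary of Theorem A.

\vskip0.2cm
\noindent{\bf Theorem C.} {\it If two non-constant meromorphic functions share four values, one of them counting multiplicities, then they share all four values counting multiplicities.}
\vskip0.2cm

We follow the scheme by which Pakovich \cite{p} solved the equation $P(f)=Q(g)$ in entire functions. One regards $f,g$ as a parametrization of an algebraic curve, factors it through the normalization, and so replaces a transcendental problem by a classification of coverings. In \cite{p} the curve is given by the equation, whereas for \eqref{1} it has to be produced. We observe that $f$ and $g$ are asymptotically local isometries of Poincar\'e metrics. By Ratner's theorem their local limits lie on unramified algebraic correspondences of $\CP\setminus A$, and we classify these correspondences. A count of intersections then shows that $f,g$ themselves parametrize one of them.

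Several ingredients are borrowed. The use of the Poincar\'e metric in value distribution goes back to F.~Nevanlinna and Ahlfors. Currents associated with entire curves are used as in \cite{mc}. Margulis' theorem was applied to unramified correspondences in \cite{mo}. The final count reflects the known negativity of the normal bundle of a modular correspondence.

In the second section we relate \eqref{1} to a class of algebraic curves which we call admissible. In the third section these curves are classified. The fourth section contains the proofs of Theorems A, B, and C.

\section{Reduction}

Set $X=\CP\setminus A$. Let $\pi:\HH\to X$ be a universal covering and $\Gamma\subset\PSL_2(\R)$ its group. Poincar\'e metrics have curvature $-1$, so the area measure $\sigma$ of $X$ has total mass $4\pi$. Denote by $\Delta$ the diagonal of $\CP\times\CP$.

Let $E\subset\CP\times\CP$ be an irreducible algebraic curve, $\hat E$ its normalization, and $x,y$ the coordinate functions on $\hat E$. We call $E$ {\it admissible} if $x,y$ are non-constant, $x^{-1}(A)=y^{-1}(A)$, and at every point outside this finite set $x$ and $y$ are unramified and $x\ne y$. The points of $x^{-1}(A)$ are called {\it cusps}, and a cusp is {\it shared} if $x=y$ at it. By the Riemann--Hurwitz formula, $x$ and $y$ have the same degree $d(E)$, and
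\begin{equation}\label{rh}
\#\{\text{cusps}\}=2d(E)+2-2\,{\rm genus}(\hat E).
\end{equation}

We use the following case of Ratner's theorem on orbit closures \cite{ra}. There are only two alternatives because the diagonal is a maximal connected subgroup of $G\times G$.

\begin{theorem}\label{ratner}
Let $\Gamma$ be a lattice in $G=\PSL_2(\R)$. Then every orbit of the diagonal action of $G$ on $\Gamma\backslash G\times\Gamma\backslash G$ is either dense, or closed and of finite volume. \qed
\end{theorem}

\begin{lemma}\label{corr}
Suppose that $\gamma\in\PSL_2(\R)$ satisfies
\begin{equation}\label{ne}
\pi(\gamma\tau)\ne\pi(\tau),\qquad\tau\in\HH.
\end{equation}
Then $\Gamma\gamma\Gamma$ contains no elliptic elements, $\gamma$ commensurates $\Gamma$, and $(\pi,\pi\circ\gamma)$ induces a universal covering of $\hat E\setminus\{\text{cusps}\}$ for an admissible curve $E$. Every admissible curve arises in this way.
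\end{lemma}

\begin{proof}
By \eqref{ne} no element of $\Gamma\gamma$ has a fixed point in $\HH$. By conjugation the same is true for $\Gamma\gamma\Gamma$. Elliptic elements form an open set, so $\Gamma\gamma\Gamma$ is not dense. Hence the orbit of $(\Gamma,\Gamma\gamma)$ is not dense, and its stabilizer $\Gamma'=\Gamma\cap\gamma^{-1}\Gamma\gamma$ is a lattice by Theorem \ref{ratner}.

Thus $\pi$ and $\pi\circ\gamma$ induce finite unramified coverings $\HH/\Gamma'\to X$, which extend to the compactification. The resulting map to $X\times X$ is injective outside a countable set. Indeed, for all but countably many $\tau$, the equalities $\tau'=\delta_1\tau$ and $\gamma\tau'=\delta_2\gamma\tau$ with $\delta_1,\delta_2\in\Gamma$ imply $\delta_1=\gamma^{-1}\delta_2\gamma\in\Gamma'$. Therefore the compactification of $\HH/\Gamma'$ is the normalization of an admissible curve.

Conversely, on an admissible curve with the cusps removed $x$ and $y$ are coverings of $X$, so their lifts to $\HH$ belong to $\PSL_2(\R)$.
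\end{proof}

For the rest of this section let $f\not\equiv g$ be transcendental functions satisfying \eqref{1}. We use the standard results of Nevanlinna theory \cite{h}. Set
$$T(r)=\tfrac12\bigl(T(r,f)+T(r,g)\bigr),\qquad Z=f^{-1}(A),\qquad Z'=\{z: f(z)=g(z)\}.$$
By the first main theorem, if the image of $(f,g)$ is not contained in a given curve of bidegree $(d,d)$, then the counting function of its intersections with this curve is at most
\begin{equation}\label{fmt}
2dT(r)+O(1).
\end{equation}

The set $Z'$ is discrete and contains the infinite set $Z$. Let $\rho|dz|$ be the Poincar\'e metric of $\Sigma=\C\setminus Z'$, let $\sigma_\Sigma$ be its area measure, and let $L(r)$ be the Poincar\'e length of the circle $|z|=r$. The functions $f,g$ map $\Sigma$ to $X$. By the Schwarz lemma the norms $\|f'\|$, $\|g'\|$ of their derivatives in the Poincar\'e metrics are at most $1$. For a measure $\mu$ on $\C$ set
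$$N(r,\mu)=\int_1^r\mu(|z|<t)\,\frac{dt}t.$$
Discrete sets and divisors are identified with their counting measures.

\begin{lemma}\label{radii}
There is a sequence $r_n\to\infty$ along which the error terms in the second main theorem and in the lemma on the logarithmic derivative, for $f$ and $g$ and any fixed values, are $o(T)$, and
\begin{equation}\label{al}
N(r,\sigma_\Sigma)\le2\pi N(r,Z')+o(T(r)),\qquad \int_1^rL(t)\frac{dt}t=o(T(r)).
\end{equation}
\end{lemma}

\begin{proof}
The first requirement holds outside a set of finite length which depends only on $f$ and $g$. Write $S(r)=\sigma_\Sigma(|z|<r)$ and $M(r)=N(r,\sigma_\Sigma)$. The distributional Laplacian of $\log\rho$ is $\sigma_\Sigma-2\pi\sum_{z\in Z'}\delta_z$. Jensen's formula and the concavity of the logarithm give
$$\frac{M(r)}{2\pi}-N(r,Z')=\frac1{2\pi}\int_0^{2\pi}\log\rho(re^{i\theta})\,d\theta+O(1)\le\frac12\log\frac{S'(r)}{2\pi r}+O(1).$$
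Outside a set of finite length we have $S'\le S^2$ and $S/r=M'\le M^2$, so the right-hand side is at most $O(\log M+\log r)$. Since $N(r,Z')=O(T)$ and $\log r=o(T)$, the first estimate in \eqref{al} follows.

Further, $L(t)^2\le2\pi tS'(t)$, whence $\int_1^rL\,dt/t\le(2\pi S(r)\log r)^{1/2}$. On the set where $S(r)\log r>M(r)^{3/2}$ we have $1/(r\log r)<M'/M^{3/2}$. Thus this set, like any set of finite length, has finite measure near infinity with respect to $dr/(r\log r)$. We may therefore choose $r_n\to\infty$ outside all these sets.
\end{proof}

Fix a non-principal ultrafilter on the indices $n$. Define the {\it density} $\dens\mu$ as the limit of $N(r_n,\mu)/T(r_n)$ along this ultrafilter. The density is linear and monotone in $\mu$.

\begin{lemma}\label{iso}
We have $\dens Z=2$, and the points of $Z$ of type $(p,q)$ with $p,q>1$ have density zero. For every Borel set $B\subset X$,
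\begin{equation}\label{eq}
\dens f^*(\sigma|_B)=\dens g^*(\sigma|_B)=\sigma(B).
\end{equation}
Furthermore, $\dens\sigma_\Sigma=4\pi$ and
\begin{equation}\label{def}
\dens\bigl((2-\|f'\|^2-\|g'\|^2)\,\sigma_\Sigma\bigr)=0.
\end{equation}
\end{lemma}

\begin{proof}
By the second main theorem, along $r_n$ both $2T(r,f)$ and $2T(r,g)$ are at most $N(r,Z)+o(T)$. By \eqref{fmt} the counting function of $Z'$, even with the multiplicities of intersection with $\Delta$, is at most $2T+O(1)$. Therefore
$$T(r_n,f)\sim T(r_n,g)\sim T(r_n),\qquad N(r_n,Z)\sim N(r_n,Z')\sim2T(r_n),$$
and multiple intersections have density zero.

For $a\in X$ the second main theorem, applied to the five values $A\cup\{a\}$, now shows that the counting function of the $a$-points of $f$ is asymptotic to $T(r_n)$. It is at most $T(r,f)+O(1)$ uniformly in $a$. Integrating over $B$, and arguing in the same way for $g$, we obtain \eqref{eq}.

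In particular, $\|f'\|^2\sigma_\Sigma$ and $\|g'\|^2\sigma_\Sigma$ have density $4\pi$. Since $\dens\sigma_\Sigma\le4\pi$ by \eqref{al}, the remaining statements follow.
\end{proof}

\begin{theorem}\label{red}
Let $z_k\in\Sigma$ be points such that $\|f'(z_k)\|\to1$, $\|g'(z_k)\|\to1$, and $f(z_k),g(z_k)$ stay in a compact subset of $X$. Let $\pi_k:\HH\to\Sigma$ be universal coverings with $\pi_k(i)=z_k$. Then a subsequence of $(f,g)\circ\pi_k$ converges locally uniformly to a map which induces a universal covering of $\hat E\setminus\{\text{cusps}\}$, where $E$ is either $\Delta$ or an admissible curve.
\end{theorem}

\begin{proof}
Choose lifts $\tilde f_k,\tilde g_k:\HH\to\HH$ whose values at $i$ stay in a compact set. By the Schwarz lemma, a subsequence converges to $\tilde f,\tilde g\in\PSL_2(\R)$. Since $f\ne g$ everywhere on $\Sigma$, the Hurwitz theorem shows that $\pi\circ\tilde f$ and $\pi\circ\tilde g$ agree either everywhere or nowhere. In the second case apply Lemma \ref{corr} to $\gamma=\tilde g\circ\tilde f^{-1}$.
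\end{proof}

The next remark permits us to pass from areas to numbers of points. Consider a family of disjoint domains $\Omega\subset\C$, each with a connected subset $\Omega'$ called its {\it core}. Assume that every arc from $\Omega'$ to $\C\setminus\Omega$ has Poincar\'e length at least $c$, where $c>0$ is independent of $\Omega$. The density of the family is defined by choosing one point in each core.

\begin{lemma}\label{core}
This density $\nu$ does not depend on the choice of points. If a positive measure $\mu$ is carried by the cores and gives each of them a mass between $m_1$ and $m_2$, then $m_1\nu\le\dens\mu\le m_2\nu$.
\end{lemma}

\begin{proof}
At most $1+L(t)/c$ cores meet the circle $|z|=t$, and every other core lies on one side of it. The statement now follows from \eqref{al}.
\end{proof}

\section{Classification of admissible curves}

We need two known results. The first is Margulis' criterion of arithmeticity (\cite{ma}, Chapter IX), stated for non-cocompact lattices.

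\begin{theorem}\label{marg}
If a non-cocompact lattice in $\PSL_2(\R)$ has infinite index in its commensurator, then it is conjugate to a group commensurable with $\PSL_2(\Z)$. \qed
\end{theorem}

The second is Beauville's list (\cite{b}, see also \cite{se}).

\begin{theorem}\label{beau}
Up to conjugacy, the torsion-free subgroups of $\PSL_2(\Z)$ of index $12$ and genus zero are the images of $\Gamma(3)$, $\Gamma_0(4)\cap\Gamma(2)$, and
\begin{equation}\label{list}
\Gamma_1(5),\qquad\Gamma_0(6),\qquad\Gamma_0(8),\qquad\Gamma_0(9).
\end{equation}
\end{theorem}

The maps $\tau\mapsto\tau/3$ and $\tau\mapsto\tau/2$ conjugate the first two groups to $\Gamma_0(9)$ and $\Gamma_0(8)$. So in $\PSL_2(\R)$ only the groups \eqref{list} have to be considered.

\begin{theorem}\label{class}
Up to a M\"obius transformation applied to both coordinates and to $A$, and up to the interchange of the coordinates, every admissible curve is parametrized birationally by one of the pairs \eqref{e1}--\eqref{e4}. Furthermore, for any fixed $A$ the following statements hold:

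$(a)$ there are only finitely many admissible curves;

$(b)$ an admissible curve $E$ has exactly $2d(E)$ shared cusps, and the branch at each of them is smooth and transversal to $\Delta$;

$(c)$ the curves \eqref{e3}, \eqref{e4} have no other cusps, while each of the curves \eqref{e1}, \eqref{e2} has two; these are of type $(1,1)$, and their images are smooth points of the union of all admissible curves.
\end{theorem}

\begin{proof}
Let $E$ be admissible and let $\gamma$ be as in Lemma \ref{corr}. The intersection number of $E$ and $\Delta$ is $2d(E)$, and all intersections occur at shared cusps. Consider a shared cusp over $a\in A$. Normalize $\pi$ so that $a$ corresponds to $\infty$ and the stabilizer of $\infty$ in $\Gamma$ is generated by $\tau\mapsto\tau+1$. Replacing $\gamma$ by an element of $\Gamma\gamma\Gamma$, we may assume that it fixes $\infty$. Since $\gamma$ commensurates $\Gamma$,
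\begin{equation}\label{gam}
\gamma\tau=\frac{q\tau+\beta}p,\qquad\beta\in\R,
\end{equation}
with coprime positive integers $p,q$. The stabilizer of $\infty$ in $\Gamma\cap\gamma^{-1}\Gamma\gamma$ is generated by $\tau\mapsto\tau+p$, so the cusp has type $(p,q)$. If $p=q=1$, then $\beta\notin\Z$. In this case the branch has slope $e^{2\pi i\beta}\ne1$ and is transversal to $\Delta$.

Suppose first that all shared cusps are of type $(1,1)$. Then there are $2d(E)$ of them. By \eqref{rh}, the complement of the remaining cusps in $\hat E$ is a torus or $\C^*$. Lifting $x,y$ to its universal covering, we obtain functions on $\C$ which share four values counting multiplicities. By Nevanlinna's theorem quoted in the introduction, $E$ is the curve \eqref{e1}.

Suppose now that $pq\ge2$ in \eqref{gam}. The commensurator of $\Gamma$ contains the translations by $(q/p)^n$, $n\in\Z$, and so is not discrete. By Theorem \ref{marg}, a conjugate of $\Gamma$ is commensurable with $\PSL_2(\Z)$. This conjugate is generated by parabolic elements. Each of them has a power in $\PSL_2(\Z)$ and therefore belongs to $\PSL_2(\Q)$. The group preserves the sum of the finitely many images of $\Z^2$ under its elements, which is a lattice in $\Q^2$. Thus $\Gamma$ is conjugate to a subgroup of $\PSL_2(\Z)$, and comparison of areas shows that the index is $12$.

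By Theorem \ref{beau} we may take $\Gamma$ to be the group in \eqref{list} of level $N\in\{5,6,8,9\}$. The M\"obius transformations preserving $A$ act on $A$ transitively, so we may still assume that $a$ corresponds to $\infty$ and that \eqref{gam} holds. Multiplying $\gamma$ on both sides by integer translations, we can add any integer to $\beta$. Since $\Gamma\gamma\Gamma$ has no elliptic elements, computing traces gives
\begin{equation}\label{tr}
|q\delta_{11}+p\delta_{22}+(\beta+m)\delta_{21}|\ge2\sqrt{pq},\qquad(\delta_{ij})\in\Gamma,\quad m\in\Z.
\end{equation}

Assume, as we may, that $|\beta|\le1/2$. Taking $\delta_{11}=\delta_{22}=1$, $\delta_{21}=kN$, and $m=0$, we see that the progression $p+q+kN\beta$, $k\in\Z$, avoids an open interval of length $4\sqrt{pq}\ge4\sqrt2$. Its step is at most $9/2<4\sqrt2$. Hence $\beta=0$. In particular, for a given $A$,
\begin{equation}\label{uniq}
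\text{$E$ is determined by $a$ and $(p,q)$.}
\end{equation}

Next take $\delta_{11}=\delta_{22}=1$, $\delta_{21}=N$, and let $m$ vary. We obtain $N\ge4\sqrt{pq}$, so $pq\le5$. Interchanging the coordinates if necessary, we may assume that $p=1$. The inequality $N\ge4\sqrt q$ leaves the possibilities
$$N=6,\ q=2;\qquad N=8,\ 2\le q\le4;\qquad N=9,\ 2\le q\le5.$$
Five of them contradict \eqref{tr} with $\delta_{21}=N$ and $m=-1$:
$$\begin{array}{c|ccccc}
(N,q)&(8,2)&(8,4)&(9,2)&(9,3)&(9,5)\\ \hline
(\delta_{11},\delta_{22})&(3,3)&(1,1)&(2,5)&(2,5)&(1,1)\\
q\delta_{11}+\delta_{22}-N&1&-3&0&2&-3
\end{array}$$
Therefore $\Gamma=\Gamma_0(N)$ and $\gamma\tau=q\tau$, where
$$(N,q)=(6,2),\quad(8,3),\quad\text{or}\quad(9,4),$$
and $\hat E=X_0(Nq)$. Thus for each $q=2,3,4$ there is, up to a M\"obius transformation, at most one admissible curve with a shared cusp of type $(1,q)$.

The pairs \eqref{e2}, \eqref{e3}, \eqref{e4} provide such curves. Indeed, the functions in these pairs have degrees $d=2,4,6$. On the corresponding compact curves the set $U^{-1}(A)=V^{-1}(A)$ has $6,8,12$ points, so by the Riemann--Hurwitz formula there is no ramification elsewhere. The $2d$ shared points exhaust the solutions of $U=V$. Finally, in each case some value has exactly one shared point of type $(1,q)$, so the parametrization is birational.

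This proves the classification. Statement $(b)$ is seen from the examples. Curves \eqref{e1} occur only if $A$ is equivalent to $\{0,\infty,1,-1\}$, and for this set they are $y=1/x$ and $y=-x$. Together with \eqref{uniq} this gives $(a)$.

The unshared cusps of these two curves lie over the four distinct points $(0,\infty)$, $(\infty,0)$, $(1,-1)$, $(-1,1)$. Curves \eqref{e2} occur only if $A$ is equivalent to $\{0,\infty,1,-1/8\}$, which is not equivalent to the previous set. For this $A$, the curve \eqref{e2} and its transpose realize both types $(1,2)$ and $(2,1)$ over each value. By \eqref{uniq} there are no other curves of this kind. Their unshared cusps $t=\infty,0$ are of type $(1,1)$ and lie over the four distinct points $(0,\infty)$, $(1,-1/8)$, $(\infty,0)$, $(-1/8,1)$. This proves $(c)$.
\end{proof}

\section{Proofs of Theorems A, B, and C}

We keep the assumptions and notation of Section 2. Let $E_1,\dots,E_m$, $m\ge0$, be all the admissible curves for $A$. Set $d_i=d(E_i)$ and $E_0=\Delta$. All four cusps of $E_0$ are regarded as shared.

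\begin{lemma}\label{cur}
There are numbers $\lambda_i\ge0$ such that
\begin{equation}\label{T}
\dens\,(f,g)^*\alpha=\sum_{i=0}^m\lambda_i\int_{E_i}\alpha
\end{equation}
for every smooth $2$-form $\alpha$ with compact support in $X\times X$. Furthermore,
\begin{equation}\label{sum}
\lambda_0=0,\qquad\sum_{i=1}^md_i\lambda_i=1.
\end{equation}
\end{lemma}

\begin{proof}
By the Schwarz lemma $|(f,g)^*\alpha|\le C\sigma_\Sigma$. Hence the left-hand side of \eqref{T} defines a positive $(1,1)$-current on $X\times X$. It is closed by the Stokes theorem and \eqref{al}.

If the support of $\alpha$ misses $\bigcup E_i$, then Theorem \ref{red} shows that $2-\|f'\|^2-\|g'\|^2$ is bounded below by a positive constant on the preimage of this support in $\Sigma$. By \eqref{def} the current vanishes on $\alpha$. A closed positive $(1,1)$-current on a surface which is supported on a curve is a non-negative combination of the components of this curve (\cite{d}, Chapter III, \S2). This proves \eqref{T}.

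For a compact set $K\subset X$, the restriction of $\sigma_\Sigma$ to the set where $(f,g)\notin K\times K$ has density at most $2\sigma(X\setminus K)$, by \eqref{eq} and \eqref{def}. Consequently \eqref{T} remains true for every smooth non-negative $(1,1)$-form $\alpha$ on $X\times X$ such that $(f,g)^*\alpha\le C\sigma_\Sigma$. Taking $\alpha=x^*\sigma$, we obtain
\begin{equation}\label{sum1}
\lambda_0+\sum_{i\ge1}d_i\lambda_i=1.
\end{equation}

Choose the coordinate so that $A\subset\C$, and consider the cross-ratio
$$\psi(x,y)=\frac{(x-a_1)(y-a_2)}{(x-a_2)(y-a_1)}=1+\frac{(a_1-a_2)(x-y)}{(x-a_2)(y-a_1)}.$$
It is holomorphic on $X\times X$, and $\psi(f,g)$ omits $0,1,\infty$ on $\Sigma$. The spherical metric is bounded by a multiple of the Poincar\'e metric of $\C\setminus\{0,1\}$. So, by the Schwarz lemma, \eqref{T} applies to the pull-back under $\psi$ of the spherical area form of total mass one. Since $\psi$ is constant on $\Delta$, along our ultrafilter
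$$\frac{T(r_n,\psi(f,g))}{T(r_n)}\longrightarrow\sum_{i\ge1}\lambda_i\deg(\psi|_{\hat E_i}).$$
The function $\psi(f,g)\not\equiv1$ equals $1$ on $f^{-1}\{a_3,a_4\}$. Hence this limit is at least $\dens f^{-1}\{a_3,a_4\}$. On the other hand, counting the solutions of $\psi=1$ by means of Theorem \ref{class}$(b)$, we see that $\deg(\psi|_{\hat E_i})$ is the number of shared cusps of $E_i$ over $a_3$ and $a_4$.

Exchange the roles of $\{a_1,a_2\}$ and $\{a_3,a_4\}$ and add the two inequalities. We get
$$2=\dens Z\le\sum_{i\ge1}2d_i\lambda_i,$$
which together with \eqref{sum1} yields \eqref{sum}.
\end{proof}

In particular $m\ge1$. Let $\Phi(x,y)=0$ be the reduced equation of $E_1\cup\dots\cup E_m$. Its bidegree is $(d,d)$, where $d=\sum_{i\ge1}d_i$. Near a point where $x$ or $y$ is infinite we use the coordinate $1/x$ or $1/y$ and the corresponding local equation. For $w\in\hat E_i$, $i\ge1$, set
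$$\kappa(w)=\begin{cases}\ord_w\Phi_y+q&\text{if $w$ is a cusp of type $(p,q)$,}\\ \ord_w\Phi_y&\text{otherwise.}\end{cases}$$
Along the curve $\Phi=0$ the derivative $\Phi_y$ is a section of the line bundle of bidegree $(d,d-2)$. The numbers $q$ add up to $4d_i$. Hence
\begin{equation}\label{kap}
\sum_{w\in\hat E_i}\kappa(w)=(2d+2)d_i.
\end{equation}
Since $\Phi_xdx+\Phi_ydy=0$ on $\hat E_i$, at a cusp we also have $\kappa(w)=\ord_w\Phi_x+p$. So the definition is symmetric in $x$ and $y$.

Let $W$ be the finite set consisting of the shared cusps of $E_0,\dots,E_m$ and of the points with $\kappa>0$ which are not cusps. At each $w\in W$ one of $x,y$ is a local coordinate. We describe the construction for $x$; otherwise the roles of $x,f$ and $y,g$ are exchanged.

Choose small concentric coordinate discs $D'_w\Subset D_w$ around the points $w\in W$. We require that the closures of the $D_w$ be disjoint and contain no cusps and, for $i\ge1$, no zeros of $\Phi_y$, except possibly $w$. If $w$ is a cusp, we also require that the closure of $D_w$ lie in the horocyclic neighbourhood of $w$ of area $1/2$. On $D_w$ we have $y=y_w(x)$ with $y_w$ holomorphic.

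An {\it $\varepsilon$-sheet at $w$} is a component $\Omega$ of $f^{-1}(x(D_w))$ which is mapped by $f$ conformally onto $x(D_w)$ and on which
$$|g-y_w(f)|<\varepsilon.$$
Its core and its centre are the preimages in $\Omega$ of $x(D'_w)$ and $x(w)$. By the Schwarz lemma, Lemma \ref{core} applies to the family of $\varepsilon$-sheets at $w$. Let $\nu_w(\varepsilon)$ be its density.

For small $\varepsilon$, the cores of sheets at different points of $W$ are disjoint. Indeed, two sheets with intersecting cores have in common a coordinate disc whose radius is independent of $\varepsilon$. If this happened for arbitrarily small $\varepsilon$, then two different branches would have an open piece in common.

\begin{lemma}\label{sheets}
If $w\in W\cap\hat E_i$, then $\nu_w(\varepsilon)\to\lambda_i$ as $\varepsilon\to0$. Furthermore, for every $\varepsilon>0$, all points of $Z$ outside a set of density zero are centres of $\varepsilon$-sheets at shared cusps.
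\end{lemma}

\begin{proof}
Choose a point of $D'_w\setminus\{w\}$ whose image is a smooth point of $\bigcup_{j\ge0}E_j$. Take $\alpha=\chi(x,y)\,x^*\sigma$, where $\chi\ge0$ is smooth, is supported in a small neighbourhood of this image, and is normalized by $\int_{E_i}\alpha=1$. By \eqref{T}, $\dens\,(f,g)^*\alpha=\lambda_i$. The core of every $\varepsilon$-sheet at $w$ carries the mass $1+O(\varepsilon)$ of this measure. Therefore
\begin{equation}\label{up}
\nu_w(\varepsilon)\le\lambda_i+O(\varepsilon).
\end{equation}

Suppose that $w$ is not a cusp. Let $z_k$ be a sequence as in Theorem \ref{red} with $(f,g)(z_k)\in\operatorname{supp}\chi$. Any limiting covering maps a neighbourhood of the base point conformally onto a neighbourhood of $\overline{D_w}$. Hence $z_k$ lies in the core of an $\varepsilon$-sheet at $w$ for large $k$. It follows that $2-\|f'\|^2-\|g'\|^2$ is bounded below by a positive constant on the part of the support of $(f,g)^*\alpha$ outside these cores. By \eqref{def} this part contributes nothing to the density, and so $\nu_w(\varepsilon)=\lambda_i+O(\varepsilon)$.

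We now prove the second statement. Suppose that the exceptional points of $Z$ have positive density. By the first main theorem, points of type $(p,q)$ with $p+q>K$ have density at most $8/K$. So by Lemma \ref{iso} some set of exceptional points of positive density has one value $a\in A$ and one type $(p,q)$, where $\min(p,q)=1$.

The horocyclic neighbourhoods of area $1$ of the punctures of $\Sigma$ are embedded and disjoint. Take the neighbourhoods of area $1/2$ as their cores. By \eqref{def} and Lemma \ref{core}, our set contains a sequence $z_k$ for which the integral of $(2-\|f'\|^2-\|g'\|^2)\sigma_\Sigma$ over the core tends to zero.

Normalize universal coverings $\pi_k:\HH\to\Sigma$ and $\pi:\HH\to X$ so that $z_k$ and $a$ correspond to $\infty$, with stabilizers generated by $\tau\mapsto\tau+1$. The lifts of $f,g$ can be chosen so that
$$\tilde f_k(\tau+1)=\tilde f_k(\tau)+p,\qquad\tilde g_k(\tau+1)=\tilde g_k(\tau)+q.$$
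There are points $\tau_k$ with $0\le\Re\tau_k\le1$ and $2\le\Im\tau_k\le3$ at which the norms of the derivatives of both lifts tend to $1$. Along a subsequence, the maps
$$\bigl(\tilde f_k-\Re\tilde f_k(\tau_k)\bigr)/\Im\tilde f_k(\tau_k)$$
converge to some $F\in\PSL_2(\R)$, and $p/\Im\tilde f_k(\tau_k)$ tends to the finite non-zero constant $F(\tau+1)-F(\tau)$. The same holds for $\tilde g_k$. After integer translations and passage to a subsequence we thus have
$$\tilde f_k\to p\tau+b,\qquad\tilde g_k\to q\tau+b',\qquad b,b'\in\R.$$
As in the proof of Theorem \ref{red}, the limit parametrizes one of the curves $E_j$.

The functions $e^{2\pi i\tilde f_k}$ and $e^{2\pi i\tilde g_k}$ are bounded holomorphic functions of $\zeta=e^{2\pi i\tau}$ in the unit disc. Hence $f$ and $g$, as functions of $\zeta$, converge uniformly on $|\zeta|\le e^{-2\pi}$, the centre included. Since $\min(p,q)=1$, the variable $\zeta$ is the horocyclic coordinate at a shared cusp of $E_j$. So $z_k$ is the centre of an $\varepsilon$-sheet for large $k$, a contradiction.

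It follows that the sum of $\nu_w(\varepsilon)$ over all shared cusps is at least $\dens Z=2$. The corresponding numbers $\lambda_i$ add up to $4\lambda_0+\sum_{i\ge1}2d_i\lambda_i=2$, by Theorem \ref{class}$(b)$ and \eqref{sum}. In view of \eqref{up}, this proves the first statement for cusps as well.
\end{proof}

\begin{lemma}\label{zeros}
Suppose that $\Phi(f,g)\not\equiv0$, and let $w\in W\cap\hat E_i$, $i\ge1$. If $\varepsilon$ is small, then $\Phi(f,g)$ has at least $\kappa(w)$ zeros, counting multiplicities, in the core of every $\varepsilon$-sheet at $w$. If $w$ is a cusp, then the centre of such a sheet has the same type as $w$.
\end{lemma}

\begin{proof}
Write $\Phi(x,y)=(y-y_w(x))\Phi_1(x,y)$, so that $\Phi_1=\Phi_y$ on the branch $y=y_w(x)$. By the Rouch\'e theorem, $\Phi_1(f,g)$ has $\ord_w\Phi_y$ zeros in the core.

If $w$ is a cusp of type $(1,q)$ over $a$, then by the same theorem $g-a$ has $q$ zeros in the core. By \eqref{1} all of them are at the centre, which is the only $a$-point of $f$ in the sheet. Thus $g-a$ and $y_w(f)-a$ both vanish to order $q$ at the centre. So $g-y_w(f)$ contributes at least $q$ further zeros.
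\end{proof}

\noindent{\it Proof of Theorem A.}
We first show that the image of $(f,g)$ lies on an admissible curve. For this purpose we may replace $f,g$ by $f(e^z),g(e^z)$, and so assume that they are transcendental.

Suppose that $\Phi(f,g)\not\equiv0$. Let $e_i$ be the number of unshared cusps of $E_i$. By Theorem \ref{class}$(c)$, $\kappa=1$ at each of them. Apply \eqref{fmt} and Lemmas \ref{core}, \ref{sheets}, \ref{zeros}, and let $\varepsilon\to0$. Using \eqref{kap} and \eqref{sum}, we obtain
$$2d\ \ge\ \sum_{i\ge1}\lambda_i\bigl((2d+2)d_i-e_i\bigr)\ =\ 2d+\sum_{i\ge1}\lambda_i(2d_i-e_i).$$
For the curves \eqref{e1}, \eqref{e2}, \eqref{e3}, \eqref{e4} the number $2d_i-e_i$ equals $0,2,8,12$ respectively. Hence $\lambda_i=0$ unless $E_i$ is a curve of the form \eqref{e1}.

By \eqref{sum} such a curve is present, so $A$ is equivalent to $\{0,\infty,1,-1\}$. By Lemmas \ref{sheets} and \ref{zeros}, the points of $Z$ of type other than $(1,1)$ have density zero. The preimage of some value in $A$ has positive density, and the M\"obius symmetries of $A$ are transitive. We may therefore assume that $A=\{0,\infty,1,-1\}$ and $\dens f^{-1}\{0\}>0$.

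Consider the logarithmic derivative
$$H=\frac{2ff'}{f^2-1}-\frac{2gg'}{g^2-1}$$
of $(f^2-1)/(g^2-1)$. Its poles are simple and occur only at points of $Z$ with unequal multiplicities. By the lemma on the logarithmic derivative, $T(r_n,H)/T(r_n)\to0$ along our ultrafilter. But $H$ vanishes on the set $f^{-1}\{0\}$ of positive density, so $H\equiv0$. Thus $(f^2-1)/(g^2-1)$ is constant, and its value at a common zero of $f$ and $g$ is $1$. Therefore $g=-f$. Since the curve $y=-x$ is admissible, this contradicts the assumption $\Phi(f,g)\not\equiv0$.

So the original functions $f,g$ map $\C$ into an admissible curve $E$. As in \cite{bn}, \cite{p}, this map lifts to the normalization: $f=x\circ h$ and $g=y\circ h$ for a holomorphic map $h:\C\to\hat E$. By Theorem \ref{class} we may assume that $(x,y)$ is one of the pairs \eqref{e1}--\eqref{e4}. Finally, \eqref{1} implies that $h$ omits the unshared cusps, which in the first two cases are $t=0$ and $t=\infty$. \qed

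\vskip0.2cm
\noindent{\it Proof of Theorem B.}
The condition is necessary by Theorem A. It is sufficient because the pairs \eqref{e1}, \eqref{e2}, \eqref{e4} lift to the universal covering $\C$ of the corresponding curves. \qed

\vskip0.2cm
\noindent{\it Proof of Theorem C.}
We may assume that $f\not\equiv g$. In cases 2), 3), 4) of Theorem A the map $h$ is onto $\C^*$ or onto the elliptic curve. Indeed, it lifts to a non-constant entire function, which by the Picard theorem cannot omit an infinite fibre of the universal covering. In these cases every value in $A$ is taken by $U$ and $V$ with different multiplicities at some point of the curve. The same is then true for $f$ and $g$, contrary to the assumption. Hence case 1) holds, and in this case all multiplicities agree. \qed

\end{document}
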